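# Second-order cube root asymptotics: exact bias, the Berry–Esseen exponent, and the limits of divide and conquer

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study cube-root estimators defined by linear thresholds in any fixed dimension, including the maximum score estimator and the inverse of isotonic regression. We prove that their bias is $bn^{-2/3}+o(n^{-2/3})$ and identify $b$. We also prove that the Kim–Pollard limit theorem holds with error $n^{-1/3+o(1)}$ uniformly over convex sets, and that this exponent is optimal. As a consequence, averaging local estimates from $N$ observations gives centred normal limits with $o(N^{2/5})$ machines, and in general with no more. With $N^{2/5}$ machines it is minimax rate optimal over twice differentiable models.

## 1. Introduction

Cube-root estimators converge at rate $n^{-1/3}$ to the maximizer of a Gaussian process (Kim and Pollard [9]). They have no linear expansion, and little is known beyond this limit.

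The gap matters in distributed computing. Split $N=mn$ observations among $m$ machines and average the local estimates. Banerjee, Durot and Sen [2] and Shi, Lu and Song [14] found that the average can converge faster than the full-sample estimator. The gain is governed by the bias, whose exact order is left open in [2].

The average is also superefficient: its maximal risk is poor when only one derivative of the regression function is controlled [2]. For this reason Banerjee and Durot [1] replaced averaging by a scheme in which each machine sends more than $N^{1/3}$ numbers.

**Best previous results.**

- *Bias, any dimension.* For an abstract class of M-estimators, [14] proves asymptotic normality of the average when $m=o(n^{1/6}/\log^{4/3}n)$. Up to logarithms, this corresponds to a bias bound of $n^{-5/12}$, to $N^{1/7}$ machines and to the rate $N^{-5/14}$. The restriction on the number of machines motivates the smoothed methods of [4].
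- *Bias, dimension one.* For the inverse isotonic estimator, [2] proves a bias of $o(n^{-1/2})$, giving $N^{1/4}$ machines and the rate $N^{-3/8}$. For isotonic fitted values with fixed design, Dai, Song, Barber and Raskutti [7] obtain the worst-case order $n^{-2/3}$ up to logarithms.
- *Distribution.* Han and Kato [8] prove a Berry–Esseen bound of $n^{-1/3}$ up to logarithms for univariate isotonic regression. Recent high-dimensional central limit theorems allow general covariances [6, 12], but the event that a maximizer lies in a given set is not a rectangle, and we do not use them.

To my knowledge, the leading bias term was not known for any of these estimators. For $d\ge2$, neither the order of the bias nor the Berry–Esseen exponent was known. We determine all three.

The proofs build on several known ideas: studying a maximizer through the expected maximum [13, 14], the add-one-point identity [10], softmax smoothing [5], and using the Gaussian part of an interpolation for smoothing [11].

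## 2. Results

Let $Z_i=(T_i,U_i,Y_i)\in\mathbb R\times\mathbb R^d\times\mathbb R$ be i.i.d. with law $P$. For $\theta$ in a compact set $\Theta\subset\mathbb R^d$, put
$$S_n(\theta)=\sum_{i=1}^nY_i\,1\{T_i\le U_i\cdot\theta\},\qquad M(\theta)=\mathbb ES_1(\theta).$$
An *estimator* $\hat\theta_n$ is any measurable point of the closed convex hull of the set of maximizers of $S_n$. The *central* estimator is the centre of the smallest ball containing that set.

Let $\theta_0$ maximize $M$. Replacing $T$ by $T-U\cdot\theta_0$, we take $\theta_0=0$. Primes denote derivatives in $t$. We assume the following for some $c_0\in(0,1)$.

**(A1)** $|U|\le1$, $\mathbb Ee^{c_0|Y|}\le1/c_0$, $B(0,c_0)\subset\Theta\subset B(0,1/c_0)$, and $M(0)-M(\theta)\ge c_0|\theta|^2$ on $\Theta$.

**(A2)** On $\{|t|\le c_0\}$, $P=p(t,u,y)\,dt\,\pi_u(dy)\,P_U(du)$, where $\int e^{c_0|y|}\pi_u(dy)\le1/c_0$. The function $p$ is $C^2$ in $t$, and $p,|p'|,|p''|\le1/c_0$.

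**(A3)** For a.e. $u$, the measure $p(0,u,y)\pi_u(dy)$ gives mass at least $c_0$ to each of $[c_0,1/c_0]$ and $[-1/c_0,-c_0]$.

The exact constant requires a lattice or non-lattice condition.

**(A4)** $Y$ lies in a closed subgroup $\mathbb G$ of $\mathbb R$. For a.e. $u$, the support of $p(0,u,y)\pi_u(dy)$ generates a dense subgroup of $\mathbb G$.

Maximum score estimation and linear classification under 0–1 loss have this form, with $Y=\pm1$ and one coefficient normalized. So do the search for a linear treatment rule with known propensities and, locally, Chernoff's mode estimator. No model for $Y$ needs to be correctly specified.

Define
$$\alpha(t,u)=\int y\,p\,d\pi_u,\qquad v(t,u)=\int y^2p\,d\pi_u,\qquad V=-\mathbb E[\alpha'(0,U)UU^\top].$$
Let $W$ be Gaussian white noise with control measure $v(0,u)\,ds\,P_U(du)$. For bounded $g$, set
$$G_g(h)=\int g(u)\big(1\{s\le u\cdot h\}-1\{s\le0\}\big)\,W(ds,du),\qquad G=G_1.$$
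The Kim–Pollard limit is $\tau=\arg\max_h\{G(h)-\frac12h^\top Vh\}$. It is symmetric about $0$. Put $\Sigma=\mathbb E\tau\tau^\top$ and $g_*(u)=u\,v'(0,u)/v(0,u)$.

**Theorem 1 (bias).** Assume (A1)–(A3).

(a) Every estimator satisfies $|\mathbb E\hat\theta_n-\theta_0|\le Cn^{-2/3}$, with $C=C(c_0,d)$.

(b) Assume also (A4), and use the central estimator if $\mathbb G\ne\mathbb R$. Then
$$n^{2/3}(\mathbb E\hat\theta_n-\theta_0)\to b:=\tfrac12V^{-1}\Big\{\mathbb E\big[\alpha''(0,U)(U^\top\Sigma U)U\big]+\mathbb EG_{g_*}(\tau)\Big\}.$$

**Theorem 2 (Berry–Esseen).** Under (A1)–(A3), every estimator satisfies
$$\sup_{\mathcal C\text{ convex}}\big|\mathbb P(n^{1/3}(\hat\theta_n-\theta_0)\in\mathcal C)-\mathbb P(\tau\in\mathcal C)\big|\le n^{-1/3+o(1)}.$$
If Theorem 1(b) applies and $b\ne0$, the left side equals $n^{-1/3+o(1)}$.

**Corollary 3 (divide and conquer).** Assume (A1)–(A3). Let $\bar\theta$ be the average of $m$ independent copies of $\hat\theta_n$, and let $N=mn$.

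(a) Uniformly over models with a given $c_0$,
$$\mathbb E|\bar\theta-\theta_0|^2\le CN^{-2/3}\big\{m^{-1/3}+(m/n)^{2/3}\big\}.$$
For $m\asymp N^{2/5}$ this is $O(N^{-4/5})$. For small $c_0$, that is the minimax rate over the class, even for estimators that see all the data.

(b) If $m\to\infty$ and $m=o(N^{2/5})$, then $\sqrt m\,n^{1/3}(\bar\theta-\theta_0)\Rightarrow\mathrm N(0,\Sigma)$.

(c) Suppose Theorem 1(b) applies. If $m/n^{2/3}\to\lambda\in(0,\infty)$, the limit is $\mathrm N(\sqrt\lambda\,b,\Sigma)$. If $b\neq0$ and $n\to\infty$, the risk is $o(N^{-2/3})$ exactly when $m\to\infty$ and $m=o(\sqrt N)$.

So one more derivative removes the curse of superefficiency. Averaging, which sends $d$ numbers per machine, then beats the full-sample rate uniformly.

**Isotonic regression.** Let a response $R$ have decreasing mean $\mu(x)$ and variance $\sigma^2(x)$ given $X=x\in[0,1]$, and let $X$ have density $f$. Suppose $\mu(x_0)=a$ and $\mu'(x_0)<0$ at an interior point. The inverse isotonic estimator of [1, 2] is the case $T=X$, $U=1$, $Y=R-a$.

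The assumptions hold for Gaussian or binary responses when $f,\mu,\sigma$ are $C^2$ and $f,\sigma>0$. With ties resolved at the midpoint,
$$\mathbb E\hat\mu_n^{-1}(a)-x_0=\operatorname{Var}(\mathsf C)\Big(\frac{4\sigma^2}{nf\mu'^2}\Big)^{2/3}\Big(\frac{(\sigma^2)'}{\sigma^2}-\frac{\mu''}{2\mu'}\Big)+o(n^{-2/3}).\tag{1}$$
Here $\mathsf C$ has Chernoff's distribution, and all functions are evaluated at $x_0$. In particular, $b$ is generically nonzero.

We do not treat the fitted value $\hat\mu_n(x_0)$, unbounded $U$, or the heterogeneous samples of [1].

## 3. First-order facts

Write $\varepsilon=n^{-1/3}$ and $\pi(du,dy)=\pi_u(dy)P_U(du)$. Let $p_0,p_0',p_0''$ denote values at $t=0$. Constants $C,c_1$ depend only on $c_0$, $d$ and any subscripts. A quantity is *negligible* if it is $O(n^{-k})$ for every $k$. An event holds *w.o.p.* (with overwhelming probability) if its complement has negligible probability.

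Near $0$ we have $M(\theta)-M(0)=\mathbb E\int_0^{U\cdot\theta}\alpha(t,U)\,dt$. Hence
$$\int uy\,p_0\,d\pi=0,\qquad V=-\int uu^\top y\,p_0'\,d\pi\succeq2c_0I.\tag{2}$$
Since $\alpha'$ and $U$ are bounded, it follows that
$$\mathbb P(|U\cdot h|\ge c_1|h|)\ge c_1\quad\text{for all }h.\tag{3}$$
A half-space *splits* a set if it contains some but not all of its points. By (3), the half-spaces $\{\theta:t\le u\cdot\theta\}$ that split a set $E$ have $dt\,P_U(du)$-measure between $c_1^2\operatorname{diam}E$ and $\operatorname{diam}E$.

Put
$$\mathcal N_c=\{\theta\in\Theta:S_n(\theta)\ge\max S_n-c\},\qquad D_c=\operatorname{diam}\mathcal N_c,\qquad L=n^{1/4}.$$
Let $\xi_n(f)=\sum_{i\le n}(f(Z_i)-Pf)$. For $w=w(u,y)$, define
$$\xi_n^w(\theta,\beta)=\xi_n\big(w\,(1\{t\le u\cdot\theta+\beta\}-1\{t\le0\})\big),\qquad \bar w(u)=\frac{\int wy\,p_0\,d\pi_u}{v(0,u)}.$$

**Lemma 4.**

(a) $\|\sup_{\mathcal N_c}|\theta|\|_k\le C_k(\varepsilon+\sqrt{c/n})$ for every $k$, and $\tau$ has all moments.

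(b) $\hat\theta_n/\varepsilon\Rightarrow\tau$, and $\mathbb ED_{2L}^2=o(\varepsilon^2)$.

(c) For $0\le w\le1$ and $K\ge1$,
$$\varepsilon\,\mathbb E\xi_n^w(\hat\theta_n,0)\to\mathbb EG_{\bar w}(\tau),\qquad\varepsilon\,\mathbb E\sup_{|\beta|\le K(D_L+1/n)}|\xi_n^w(\hat\theta_n,\beta)-\xi_n^w(\hat\theta_n,0)|\to0.$$
Both sequences are bounded by $C_K$.

*Proof.* Suppose $|w|\le1+|y|$. The functions indexed by $|\theta|+|\beta|\le\rho$ form a VC class with envelope $F=(1+|y|)1\{|t|\le\rho\}$, and $PF^k\le C_k\rho$. For $k\ge2$, the maximal inequality for VC classes [15, Theorems 2.14.1 and 2.14.5] bounds the $L^k$ norm of the supremum by $C_k(\sqrt n\|F\|_2+n^{1/k}\|F\|_k)$. Thus
$$\Big\|\sup_{|\theta|+|\beta|\le\rho}|\xi_n^w(\theta,\beta)|\Big\|_k\le C_k\sqrt{n\rho}\qquad(\rho\ge\varepsilon).\tag{4}$$
Every $\theta\in\mathcal N_c$ satisfies $\xi_n^y(\theta,0)\ge c_0n|\theta|^2-c$. Markov's inequality on dyadic shells gives (a). The same argument applies to $\tau$.

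The functional central limit theorem for VC classes [15, Theorem 2.11.22] shows that the processes $\varepsilon\xi_n^w(\varepsilon h,\varepsilon\beta)$ converge jointly and locally uniformly to continuous Gaussian processes. Its variance and Lindeberg conditions follow from (A2). In particular,
$$\varepsilon(S_n(\varepsilon h)-S_n(0))\Rightarrow G(h)-\tfrac12h^\top Vh.$$
The limit has a unique maximizer because its increments are nondegenerate [9, Lemma 2.6]. Since $\varepsilon L\to0$, the set $\mathcal N_{2L}/\varepsilon$ converges to $\{\tau\}$ in Hausdorff distance, jointly with these processes.

A covariance calculation shows that the limit of $\varepsilon\xi_n^w(\varepsilon h,0)$ is $G_{\bar w}$ plus a centred process independent of $W$. Finally, (4), (a) and Cauchy–Schwarz on dyadic shells give uniform integrability. This proves (b) and (c). ∎

By (a), we may replace $\Theta$ by a fixed ball $B(0,\delta)$ at negligible cost. Choose $\delta\le c_0/4$ so that (A3) holds with mass $c_0/2$ for all $|t|\le\delta$.

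## 4. Proof of Theorem 1

Translating the data does not change the maximum of the criterion. This yields a substitute for the missing first-order condition. We then evaluate its terms by adding one observation.

Write $S=S_n$ and $\mathcal Z_n=(Z_1,\dots,Z_n)$. For $A=\{\theta\in\Theta:t\le u\cdot\theta\}$, let
$$\Delta(t,u)=\max_AS-\max_{\Theta\setminus A}S,\qquad\max\emptyset=-\infty.$$
Adding the observation $(t,u,y)$ increases $\Delta(t,u)$ by $y$. Define
$$q_c(u)=\begin{cases}\sup\{u\cdot\theta:S(\theta)\ge\max S-c\},&c\ge0,\\ \inf\{u\cdot\theta:S(\theta)>\max S-|c|\},&c<0.\end{cases}$$
The indicator $I_c=1\{\Delta+c\ge0\}$ equals $1$ for $t<q_c(u)$ and $0$ for $t>q_c(u)$. The difference $q_c(u)-u\cdot\hat\theta_n$ is nondecreasing in $c$, nonnegative for $c\ge0$ and nonpositive for $c<0$. It is bounded by $D_{|c|}$ and is $D_{|c|}$-Lipschitz in $u$.

### 4.1 The translation identity

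**Lemma 5.** $\displaystyle\int u\int_0^y\mathbb E\,p(q_c(u),u,y)\,dc\,d\pi=O(n^{-2})$.

*Proof.* For any sample let $F=\max_\Theta S-S(0)$. It depends only on observations with $|t|\le\delta$, and it is bounded by the sum of their $|y|$. For a vector $e$ with $|e|=n^{-4}$, let $\Psi(e)$ be the mean of $F$ for the $n+1$ shifted observations $(T_i-U_i\cdot e,U_i,Y_i)$.

For this sample, $F=\max_{e+\Theta}S_{n+1}-S_{n+1}(e)$. The maximum equals $\max_\Theta S_{n+1}$ w.o.p., and $\nabla M(0)=0$. Hence $\Psi(e)-\Psi(0)=O(n|e|^2)$.

Now compute the difference another way. Collapse $\{|t|>\delta\}$ to a single point. The shift changes the law of one observation by a signed measure $\mu_e$ of total mass zero. On $\{|t|\le\delta\}$, its density with respect to $dt\,d\pi$ is $(u\cdot e)p'+O(|e|^2)$. Expanding the product measure gives
$$\Psi(e)-\Psi(0)=(n+1)\int\mathbb E[F(\mathcal Z_n,z)-F(\mathcal Z_n)]\,\mu_e(dz)+O(n^3|e|^2).$$
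Moreover,
$$F(\mathcal Z_n,z)-F(\mathcal Z_n)=\int_0^y\big(I_c(t,u)-1\{t\le0\}\big)\,dc.$$
Integrating against $p'\,dt$ gives $\int_0^y(p(q_c(u),u,y)-p_0)\,dc$. The $p_0$ term vanishes by (2). Divide by $(n+1)|e|$ and vary the direction of $e$. ∎

### 4.2 Adding one observation

Call an indicator $I(t,u;\text{sample})$ *$(c,K)$-admissible* if both of the following hold.

- It depends on the sample only through $\mathcal N_c$ and the restriction of $S-\max S$ to $\mathcal N_c$.
- It equals $1$ for $t<\psi(u)$ and $0$ for $t>\psi(u)$, where $\psi(u)-u\cdot\hat\theta$ is bounded by $KD_c$ and is $KD_c$-Lipschitz on $|u|\le1$.

For example, $I_{c'}$ is $(c,1)$-admissible when $|c'|\le c$. Put
$$\mathcal D(w,I)=\varepsilon^{-2}\int w(u,y)\,\mathbb E\big[I(t,u;\mathcal Z_n,z)-I(t,u;\mathcal Z_n)\big]\,P(dz),\qquad z=(t,u,y).$$
In particular,
$$\mathcal D(w,I_c)=\varepsilon^{-2}\int w\;\mathbb E\int_{q_c(u)}^{q_{c+y}(u)}p(t,u,y)\,dt\,d\pi.\tag{5}$$

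**Lemma 6.** Let $I$ be $(c,K)$-admissible with $c\le L$ and $K\ge1$. For $0\le w\le1$ and $0<\eta\le1$,
$$|\mathcal D(w,I)-\mathbb EG_{\bar w}(\tau)|\le C_K\,\eta\,\varepsilon^{-2}\mathbb ED_c+r_n,$$
where $r_n\le C_K\eta^{-d}$, and $r_n\to0$ for fixed $w,K,\eta$.

*Proof.* W.o.p., $|Y_{n+1}|\le L$ and all thresholds below lie in $[-c_0,c_0]$. The complementary event contributes negligibly. By exchangeability,
$$\mathbb E\,\xi_{n+1}\big(wI(\cdot\,;\mathcal Z_{n+1})\big)=(n+1)\int w\,\mathbb E\big[I(t,u;\mathcal Z_n,z)-I(t,u;\mathcal Z_{n+1})\big]\,P(dz).\tag{6}$$

Consider the right side. Adding $Z_{n+1}$ changes neither $I$ nor $D_c$ unless its half-space splits $\mathcal N_{2L}$. This has conditional probability at most $CD_{2L}$. In all cases the new $\mathcal N_c$ lies inside the old $\mathcal N_{2L}$, so $\psi$ and $D_c$ change by at most $C_KD_{2L}$.

The integral in (6) therefore differs from $\varepsilon^2\mathcal D(w,I)$ by at most $C_K\mathbb ED_{2L}^2$. The same bound holds for the change in $\mathbb ED_c$. By Lemma 4, it is at most $C_K\varepsilon^2$ and is $o(\varepsilon^2)$.

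For the left side, work with the sample of size $n+1$. Partition the unit ball into at most $C\eta^{-d}$ sets $\mathcal U_j$ of diameter at most $\eta$, and put $w_j=w1_{\mathcal U_j}$. On $\mathcal U_j$, the function $I$ lies between two indicators $1\{t\le u\cdot\hat\theta+\beta_j^\pm\}$ with
$$|\beta_j^\pm|\le2KD_c+1/n,\qquad\beta_j^+-\beta_j^-\le2K\eta D_c+2/n.$$
Consequently
$$\big|\xi_{n+1}(wI)-\xi_{n+1}(w1\{t\le u\cdot\hat\theta\})\big|\le C(nK\eta D_c+1)+\sum_j\max_\pm\big|\xi_{n+1}^{w_j}(\hat\theta,\beta_j^\pm)-\xi_{n+1}^{w_j}(\hat\theta,0)\big|.$$
Take expectations, divide by $(n+1)\varepsilon^2\sim\varepsilon^{-1}$, and apply Lemma 4(c). ∎

**Lemma 7.** $\mathbb ED_c\le C(1+c)^{d+3}\varepsilon^2$ for all $c\ge0$.

*Proof.* For $c\ge L$ this follows from $D_c\le2\delta$. Let $0<c\le L$. Apply (5) and Lemma 6 with $w=1\{y\ge c_0\}$ to the indicators $I_{-c+kc_0}$, $0\le k\le2c/c_0$. Summing over $k$ gives
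$$\mathbb E\int(q_c-q_{-c})\,dP_U\le C(1+c)\big(\eta\,\mathbb ED_c+\eta^{-d}\varepsilon^2\big).$$
By (3), the left side is at least $c_1^2\mathbb ED_{c'}$ for every $c'<c$. Let $c\downarrow c'$. Since $S$ takes finitely many values, $D_c\downarrow D_{c'}$. Now take $\eta$ to be a small constant divided by $1+c'$, and absorb the first term into the left side. ∎

It follows that, for fixed $c,K,w$, every admissible $I$ satisfies
$$\mathcal D(w,I)\to\mathbb EG_{\bar w}(\tau).\tag{7}$$

### 4.3 Ties

**Lemma 8.** For the central estimator and each $u$,
$$\mathbb E\Big|\sup_{\mathcal N_0}u\cdot\theta+\inf_{\mathcal N_0}u\cdot\theta-2u\cdot\hat\theta_n\Big|=o(\varepsilon^2).$$

*Proof.* We show that, to this order, the maximizers form at most two small clusters. Fix $K\ge1$ and consider the admissible indicators
$$I=1\{t\le\inf_{\mathcal N_0}u\cdot\theta\},\qquad I'=1\{t\le\inf_{\mathcal N_0}u\cdot\theta-KD_0\}.$$
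Let $A^*$ be the set of maximizers of $S$ within $A$. Then
$$I-I'=1\{\Delta>0\}\chi,\qquad\chi=1\{\inf_{A^*}u\cdot\theta-t<K\operatorname{diam}A^*\}.$$
Adding $(t,u,y)$ does not change $A^*$. For $y>0$ it therefore increases $I-I'$ by $1\{-y<\Delta\le0\}\chi$. By (7) with $w=1\{y>0\}$,
$$\mathbb E\iint1\{\Delta=0\}\chi\,dt\,dP_U=o(\varepsilon^2).$$

The condition $\Delta=0$ says that $A$ splits $\mathcal N_0$. If also $\chi=0$, then $\operatorname{diam}(\mathcal N_0\cap A)\le D_0/K$. The same argument treats $\mathcal N_0\setminus A$, using $y<0$ and the thresholds $\sup_{\mathcal N_0}u\cdot\theta$ and $\sup_{\mathcal N_0}u\cdot\theta+KD_0$.

Let $E_K$ be the event that $\mathcal N_0$ is not a union of two sets of diameter at most $D_0/K$. On $E_K$, every splitting half-space is counted in one of the two integrals. Hence $\mathbb E[D_0;E_K]=o(\varepsilon^2)$.

Off $E_K$, all of $\mathcal N_0$ lies within $D_0/K$ of two of its points. Let their midpoint be $\theta_*$ and their distance be $2l\le D_0$. The smallest enclosing radius is at most $l+D_0/K$. The parallelogram law gives
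$$|\hat\theta_n-\theta_*|^2\le(l+D_0/K)^2-l^2\le2D_0^2/K.$$
So the expectation in the lemma is at most $C\,\mathbb ED_0/\sqrt K+o(\varepsilon^2)$. Apply Lemma 7 and let $K\to\infty$. ∎

### 4.4 Conclusion

Put $J_n(c,u)=\varepsilon^{-2}\mathbb E[q_c(u)-u\cdot\hat\theta_n]$. By Lemma 7, both $|J_n|$ and its Lipschitz constant in $u$ are at most $C(1+|c|)^{d+3}$.

Expand $p$ to second order in Lemma 5. By Lemma 4, $q_c(u)/\varepsilon\Rightarrow u\cdot\tau$ with convergence of moments, and $\mathbb Eq_c^2\le C(1+|c|)\varepsilon^2$. Using (2) and dominated convergence,
$$\varepsilon^{-2}V\,\mathbb E\hat\theta_n=\int u\,p_0'\int_0^yJ_n(c,u)\,dc\,d\pi+\tfrac12\mathbb E\big[\alpha''(0,U)(U^\top\Sigma U)U\big]+o(1).\tag{8}$$
All terms on the right, including the remainder, are bounded by $C(c_0,d)$. This proves (a).

By Helly's theorem and the Lipschitz bound, every subsequence has a further subsequence along which $J_n\to J$ pointwise. It suffices to identify the limit of (8) along it.

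In (5) we may replace $p$ by $p_0$. Indeed, for fixed $c,y$ both limits of integration are at most $\sqrt\varepsilon$ in absolute value w.o.p., and Lemma 7 provides domination. Thus (7) gives, for every $c$ and every bounded $w$,
$$\int w\,[J(c+y,u)-J(c,u)]\,p_0\,d\pi=\mathbb EG_{\bar w}(\tau).\tag{9}$$
Take $c=0$ and $w=k(u)1\{c_0\le y\le1/c_0\}$ with $k$ bounded. By (A3), $\bar w$ is $k$ times a function bounded away from $0$ and $\infty$. Hence there is a bounded function $\gamma$ such that
$$\mathbb EG_g(\tau)=\int g(u)\,v(0,u)\,\gamma(u)\,dP_U\quad\text{for all bounded }g.\tag{10}$$
The right side of (9) is then $\int wy\gamma\,p_0\,d\pi$. Since $w$ is arbitrary, for $p_0\pi$-a.e. $(u,y)$ and all rational $c$,
$$J(c+y,u)-J(c,u)=y\gamma(u).\tag{11}$$

*Case $\mathbb G=\mathbb R$.* For a.e. $u$, the right-continuous function $c\mapsto J(c+,u)-c\gamma(u)$ has a dense group of periods, so it is constant. The signs of $J$ on the two sides of $0$ force this constant to vanish. Thus $J(c,u)=c\gamma(u)$.

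*Lattice case.* Rescale $Y$ so that $\mathbb G=\mathbb Z$. Then $q_c=q_{\lfloor c\rfloor}$, and (11) gives $J(c,u)=J(0,u)+\lfloor c\rfloor\gamma(u)$. Lemma 8 says that $J(0,u)+J(-1,u)=0$. Thus $J(c,u)=(\lfloor c\rfloor+\frac12)\gamma(u)$.

In both cases $\int_0^yJ(c,u)\,dc=y^2\gamma(u)/2$ for $y\in\mathbb G$. By (10), the first term of (8) tends to
$$\tfrac12\int u\,v'(0,u)\gamma(u)\,dP_U=\tfrac12\mathbb EG_{g_*}(\tau).$$
This proves (b). ∎

## 5. Proof of Theorem 2

We interpolate between the empirical and Gaussian criteria. The difficulty is that a half-space indicator is not a Cameron–Martin direction for $G$. However, near-maximizers form few clusters. On those clusters, most half-space indicators agree with a Cameron–Martin direction of controlled norm.

### 5.1 Setup

Fix a small $\kappa>0$ and put $\Lambda=n^\kappa$. Write $a\lesssim b$ if, for large $n$, $a\le C\Lambda^{k_0}b$ plus a negligible term, where $k_0$ depends only on $d$. All bounds are uniform in the parameters, sets and test functions below.

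Let $\mathcal H=\varepsilon^2\mathbb Z^d\cap B(0,\Lambda)$, so that $|\mathcal H|\le n^d$. We identify functions on $\mathcal H$ that differ by a constant. Given $x\in\mathbb R^{\mathcal H}$, rank the points by value, breaking ties in a fixed order, and let $\hat h(x)$ be the top point. In this section,
$$\mathcal N_\ell(x)=\{h:x(h)\ge\max x-\ell\},\qquad\rho_\ell(x)=\max_{h\in\mathcal N_\ell(x)}|h-\hat h(x)|.$$

Identify $A=(s,u)$ with the half-space $\{h:s\le u\cdot h\}$, and let $\nu=ds\,P_U(du)$ on $\{|s|\le2\Lambda\}$. For $\lambda\in[0,1]$, put
$$X_\lambda(h)=\varepsilon\sum_{(A,y)\in\Pi_\lambda}y1_A(h)+\sqrt\lambda\,G(h)-\tfrac\lambda2h^\top Vh.$$
Here $\Pi_\lambda$ is a Poisson process, independent of $W$, with intensity $(1-\lambda)\varepsilon^{-2}p(\varepsilon s,u,y)\,\pi_u(dy)\,d\nu$.

We use the Cameron–Martin formula in the following form, which applies because $v(0,u)\ge c_0^3$.

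**(CM)** Adding $\int k(A)1_A\,d\nu$ to $\sqrt\lambda\,G$ on $B(0,\Lambda)$ amounts to a shift of $W$ with likelihood ratio $\exp(\sigma\xi-\sigma^2/2)$. Here $\xi$ is standard normal and $\sigma\le C\lambda^{-1/2}\|k\|_{L^2(\nu)}$.

### 5.2 The near-maximizers

Write $X=X_\lambda$ and $\hat h=\hat h(X)$. The next lemma raises a small ball relative to distant points while barely changing the law of $X$.

**Lemma 9.** There is a constant $K\ge1$ with the following property. Suppose $\ell\ge\Lambda\varepsilon$, $r\le1$ and $\eta:=\Lambda\ell/\sqrt r\le1$. For each $o\in\mathcal H$ there is a random function $g$, independent of $X$, such that:

(i) w.o.p., $-K\ell\le g\le0$ on $\mathcal H$, $g=0$ on $B(o,r)$, and $g<-\ell$ outside $B(o,Kr)$;

(ii) $\mathbb P(X+g\in E)\le(1+\eta)\mathbb P(X\in E)+\text{negligible}$, for every measurable $E$.

*Proof.* Let $\mathcal A=\{A:r<|s-u\cdot o|\le2r\}$, so that $\nu(\mathcal A)=2r$. Put $f_A(h)=-|1_A(h)-1_A(o)|$. Up to an additive constant, this is $1_A$ if $o\in A$ and $-1_A$ otherwise. For $A\in\mathcal A$ it vanishes on $B(o,r)$. By (3), for large $K$,
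$$\nu\{A\in\mathcal A:f_A(h)=-1\}\ge c_1r\quad\text{whenever }|h-o|>Kr.\tag{12}$$

Suppose $\lambda\ge1/2$. Take $g=\frac{2\ell}{c_1r}\int_{\mathcal A}f_A\,d\nu$. Then (i) holds. In (CM) we have $\sigma\le C\eta/\Lambda$. So the likelihood ratio is at most $1+\eta$ w.o.p. under the shifted law, which gives (ii).

Suppose $\lambda<1/2$. Consider the pairs $(A,y)$ with $A\in\mathcal A$ and $c_0\le|y|\le1/c_0$, where $y>0$ exactly when $o\in A$. Their total intensity is $\mathsf m\asymp r\varepsilon^{-2}$. Add $k=\lceil C\ell/\varepsilon\rceil$ independent points drawn from the normalized intensity on this set.

This adds $g=\varepsilon\sum_{i\le k}|y_i|f_{A_i}$ to $X$. Since $k\ge\Lambda$, property (i) follows from (12), Hoeffding's inequality and a union bound, for suitable $C$ and $K$.

If the set contains $\mathsf n$ points, the likelihood ratio of the augmented process is
$$\frac{\mathsf n(\mathsf n-1)\cdots(\mathsf n-k+1)}{\mathsf m^k}\le\exp\Big(\frac{k(\mathsf n-\mathsf m)}{\mathsf m}\Big).$$
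Under the augmented law, $\mathsf n-\mathsf m\le k+\sqrt{\Lambda\mathsf m}$ w.o.p. Also $k\le C\eta\sqrt{\mathsf m}/\Lambda$. So the ratio is at most $1+\eta$ w.o.p. ∎

Partition $\mathcal H$ into *$r$-cells* using a grid of cubes of diameter $r$. Write $E^\rho$ for the closed $\rho$-neighbourhood of a set $E$.

**Lemma 10.** Let $\ell\ge\Lambda\varepsilon$.

(a) If $\Lambda^4\ell^2\le r\le1$, then w.o.p. $\mathcal N_\ell(X)$ meets at most $\Lambda$ of the $r$-cells.

(b) For every $\rho>0$ and $E\subset\mathbb R^d$,
$$\mathbb P\big(\hat h\in E,\ \rho<\rho_\ell(X)\le2\rho\big)\lesssim\ell\rho^{-1/2}\,\mathbb P(\hat h\in E^{3\rho}).$$

*Proof.* For each cell $B$ choose $o\in B$, put $B^+=\mathcal H\cap B(o,Kr)$, and take $g$ from Lemma 9. Each point belongs to at most $C$ of the sets $B^+$.

(a) Let $\mathsf N_\ell$ count the cells meeting $\mathcal N_\ell(X)$. Suppose $B$ is one of them and (i) holds. Then $\hat h(X+g)\in B^+$ and $\mathcal N_\ell(X)\subset\mathcal N_{(K+1)\ell}(X+g)$. By (ii), up to negligible terms,
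$$\Lambda\,\mathbb P(\mathsf N_\ell>\Lambda)\le2\sum_B\mathbb P(\hat h\in B^+,\ \mathsf N_{(K+1)\ell}>\Lambda)\le C\,\mathbb P(\mathsf N_{(K+1)\ell}>\Lambda).$$
For any fixed $j$ we can iterate $j$ times, because $(K+1)^j\le\Lambda$ for large $n$. Hence $\mathbb P(\mathsf N_\ell>\Lambda)=O(\Lambda^{-j})$ for every $j$.

(b) The claim is trivial if $\rho<\Lambda^6\ell^2$ or $\rho>2\Lambda$. Otherwise take $r=\rho/\Lambda^2$. Call $B$ a *peak cell* if the top point of $B^+$ lies in $B\cap\mathcal N_\ell(X)$.

For a peak cell, (i) implies $\hat h(X+g)\in B$. The cell containing $\hat h$ is always a peak cell. Therefore (ii) gives
$$\mathbb P(B\text{ is a peak cell},\ \hat h\notin B)\le\eta\,\mathbb P(\hat h\in B)+\text{negligible},\qquad\eta=\Lambda^2\ell/\sqrt\rho.\tag{13}$$

On the event in (b), start at a point $h\in\mathcal N_\ell(X)$ with $\rho<|h-\hat h|\le2\rho$. Repeatedly move to the top point of $B^+$, where $B$ is the current cell, until a peak cell is reached. The path stays in $\mathcal N_\ell(X)$ and never returns to a cell it has left.

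By (a), w.o.p. the final cell lies within $(K+2)\Lambda r\le\rho/2$ of $h$. So it is contained in $E^{3\rho}$ and does not contain $\hat h$. Sum (13) over the cells contained in $E^{3\rho}$. ∎

Fix a convex set $\mathcal C$, write $\Gamma$ for its boundary, and define
$$Q=\sup_{0\le\lambda\le1}\ \sup_{\rho\ge\varepsilon}\ \rho^{-1/2}\,\mathbb P(\hat h(X_\lambda)\in\Gamma^\rho)\le\varepsilon^{-1/2}.$$
A *test function* is a map $\phi:\mathbb R^d\to[0,1]$ that, for some $r\in[\varepsilon,1]$, is $1/r$-Lipschitz and is constant on every ball disjoint from $\Gamma^{2r}$.

Let $O_\ell(x)$ be the oscillation of $\phi$ on $B(\hat h(x),\rho_\ell(x))$. Sum Lemma 10(b) over the $O(\log n)$ dyadic values of $\rho$ in $[\varepsilon^2/2,2\Lambda]$, with $E=\Gamma^{2r+2\rho}$. For $\ell\ge\Lambda\varepsilon$ this gives
$$\mathbb EO_\ell(X)\lesssim\sum_\rho\min(1,\rho/r)\,\ell\rho^{-1/2}(r+\rho)^{1/2}Q\lesssim\ell Q.\tag{14}$$

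### 5.3 Derivatives in half-space directions

Let $\langle\cdot\rangle_\ell$ denote the average over $\mathcal H$ with weights proportional to $e^{x(h)/\ell}$, and put $\Phi_\ell(x)=\langle\phi\rangle_\ell$. Write $\partial_g$ for the derivative in direction $g$, and $\partial_A=\partial_{1_A}$.

**Lemma 11.** For $j=1,2,3$ and $0<\lambda\le1$,
$$\int\sup_{|\zeta|\le\Lambda\varepsilon}\big|\mathbb E\,\partial_A^j\Phi_\varepsilon(X_\lambda+\zeta1_A)\big|\,\nu(dA)\lesssim\frac{Q}{\lambda+\varepsilon^2}.$$

*Proof.* Fix $A$ and $\zeta$, and evaluate all functions at $x=X+\zeta1_A$. Let $\ell$ range over the numbers $2^k\varepsilon\le1$, $k\ge0$.

*Step 1: replacing the direction.* Let $\mathcal F$ be the family of intersections of $\mathcal H$ with unions of at most $\Lambda$ axis-parallel boxes. Then $|\mathcal F|\le e^{\Lambda^2}$. For $F\in\mathcal F$, let $[F]$ be the set of half-spaces whose indicators agree with $1_A$ on $F$. Call $F$ *$\ell$-good* if $\nu[F]\ge\ell^2/\lambda$. For such $F$, put
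$$g_F=\frac1{\nu[F]}\int_{[F]}1_{A'}\,\nu(dA').$$
Then $0\le g_F\le1$ and $g_F=1_A$ on $F$. The shift by $g_F$ has $\sigma\le C/\ell$ in (CM).

Call $A$ *$\ell$-bad* if no $\ell$-good set contains $\mathcal N_{\Lambda^5\ell}(X)$. For $\ell>1$, call every $A$ bad. We claim that w.o.p.
$$\nu\{A:A\text{ is }\ell\text{-bad}\}\lesssim\min(1,\ell^2/\lambda).\tag{15}$$
Since $\nu$ has mass $4\Lambda$, only the bound $\ell^2/\lambda$ needs proof, and only when $r':=\Lambda^{14}\ell^2\le1$.

By Lemma 10(a), w.o.p. a union $F^*$ of at most $\Lambda$ of the $r'$-cells covers $\mathcal N_{\Lambda^5\ell}(X)$. The half-spaces splitting one of these cells have measure at most $\Lambda r'$. By Sauer's lemma, the others fall into at most $C\Lambda^{d+1}$ classes according to their trace on $F^*$. Any such class containing a bad half-space has measure less than $\ell^2/\lambda$. This proves (15).

*Step 2: choosing $F$ smoothly.* Put $\beta=e^{-\Lambda^3}$. For $\ell$-good $F$, define
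$$e_{\ell,F}=\frac{\beta}{\langle1_{F^c}\rangle_\ell+\beta^2},\qquad E_\ell=1+\sum_{F\ \ell\text{-good}}e_{\ell,F},$$
$$w_{\ell,F}=e_{\ell,F}\prod_{\ell'\ge\ell}E_{\ell'}^{-1},\qquad w_*=\prod_\ell E_\ell^{-1}.$$
These weights sum to $1$ by telescoping. They have three further properties.

First, for $\|g\|_\infty\le1$ and $1\le i\le3$,
$$|\partial_g^iw_{\ell,F}|\le C\ell^{-i}w_{\ell,F}.\tag{16}$$
Bounds of this form hold for $e^{x(h)/\ell}$ and are preserved by positive sums of any length. They are equivalent to $|\partial_g^i\log w|\le C'\ell^{-i}$, so they are also preserved by products and quotients. The product over $\ell'$ contributes only a geometric series.

Second, $\langle1_{F^c}\rangle_\varepsilon\le n^d\langle1_{F^c}\rangle_\ell$, because $\varepsilon\le\ell$. Hence
$$w_{\ell,F}\langle1_{F^c}\rangle_\varepsilon\le n^d\beta.\tag{17}$$

Third, suppose $A$ is not $\ell$-bad. Then some good $F$ contains $\mathcal N_{\Lambda^4\ell}(x)$, so $\langle1_{F^c}\rangle_\ell\le n^de^{-\Lambda^4}\le\beta^2$. This gives $E_\ell^{-1}\le2\beta$. Consequently
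$$\sum_Fw_{\ell,F}\le1\{A\text{ is }2\ell\text{-bad}\}+2\beta,\qquad w_*\le1\{A\text{ is }\varepsilon\text{-bad}\}+2\beta.\tag{18}$$

*Step 3: integration by parts.* Put $O'_\ell=O_{2\Lambda\ell}(X)+n^de^{-\Lambda}$. Both $\langle\cdot\rangle_\ell$ and $\langle\cdot\rangle_\varepsilon$ give mass at most $n^de^{-\Lambda}$ to the complement of $\mathcal N_{2\Lambda\ell}(X)$. Also, $\ell^j\partial_g^j\Phi_\ell$ is the joint cumulant of $\phi$ and $j$ copies of $g$ under $\langle\cdot\rangle_\ell$. Thus, for $\|g\|_\infty\le1$,
$$|\Phi_\varepsilon-\Phi_\ell|\le CO'_\ell,\qquad|\partial_g^j\Phi_\ell|\le C\ell^{-j}O'_\ell.\tag{19}$$
The cumulant formula also gives
$$|\partial_A^j\Phi_\varepsilon-\partial_{g_F}^j\Phi_\varepsilon|\le C\varepsilon^{-j}\langle1_{F^c}\rangle_\varepsilon.$$

Insert the partition of unity into $\mathbb E\partial_A^j\Phi_\varepsilon$. In the term with $w=w_{\ell,F}$, replace the direction $1_A$ by $g=g_F$. By (17), the total error is negligible.

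For $\Psi=\Phi_\varepsilon-\Phi_\ell$, (CM) gives
$$\mathbb E[w(x)\Psi(x+tg)]=\mathbb E\big[w(x-tg)\Psi(x)e^{t\sigma\xi_F-t^2\sigma^2/2}\big].$$
Differentiate $j$ times at $t=0$. Using (16), (19) and $\sigma\le C/\ell$,
$$|\mathbb E[w\,\partial_g^j\Phi_\varepsilon]|\le|\mathbb E[w\,\partial_g^j\Psi]|+|\mathbb E[w\,\partial_g^j\Phi_\ell]|\le C\ell^{-j}\,\mathbb E\big[w\,O'_\ell\,(1+|\xi_F|)^3\big].$$
The events $|\xi_F|>\Lambda^2$ contribute negligibly, even after summing over $\mathcal F$. The $w_*$ term is bounded directly by (19) with $\ell=\varepsilon$. By (18), uniformly in $\zeta$,
$$|\mathbb E\partial_A^j\Phi_\varepsilon(x)|\lesssim\sum_\ell\ell^{-j}\,\mathbb E\big[O_{2\Lambda\ell}(X);\ A\text{ is }\ell\text{-bad or }2\ell\text{-bad}\big].$$
Integrate over $A$ and apply (14) and (15). The result is
$$\lesssim Q\sum_\ell\ell^{1-j}\min(1,\ell^2/\lambda)\lesssim\frac Q{\lambda+\varepsilon^2}.\qquad∎$$

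### 5.4 Interpolation

Put $\Phi=\Phi_\varepsilon$ and $f(h)=-\frac12h^\top Vh$. The generators of the Gaussian and Poisson parts give
$$\frac d{d\lambda}\mathbb E\Phi(X)=\mathbb E\partial_f\Phi+\frac12\int v(0,u)\,\mathbb E\partial_A^2\Phi\,d\nu-\varepsilon^{-2}\iint\mathbb E[\Phi(X+\varepsilon y1_A)-\Phi(X)]\,p(\varepsilon s,u,y)\,d\pi_u\,d\nu.$$
Expand the last term to second order in $\varepsilon y$. The remainder from $|y|>\Lambda$ is negligible. Also,
$$\varepsilon^{-1}\alpha(\varepsilon s,u)=\varepsilon^{-1}\alpha(0,u)+s\alpha'(0,u)+O(\varepsilon\Lambda^2),\qquad v(\varepsilon s,u)=v(0,u)+O(\varepsilon\Lambda).$$
By (2), $\int(\varepsilon^{-1}\alpha(0,u)+s\alpha'(0,u))1_A\,d\nu$ equals $f$ up to a constant. So the main terms cancel, and Lemma 11 yields
$$\Big|\frac d{d\lambda}\mathbb E\Phi(X_\lambda)\Big|\lesssim\frac{\varepsilon Q}{\lambda+\varepsilon^2}.$$
Integrate in $\lambda$. Since $|\Phi-\phi(\hat h)|\le O_{\Lambda\varepsilon}+n^de^{-\Lambda}$, (14) gives
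$$|\mathbb E\phi(\hat h(X_\lambda))-\mathbb E\phi(\hat h(X_1))|\lesssim\varepsilon Q.\tag{20}$$

Next we identify the endpoints. The total variation distance between $\mathrm{Bin}(n,q)$ and $\mathrm{Poisson}(nq)$ is at most $q$ [3]. Apply this to the number of observations with $|T|\le2\Lambda\varepsilon$. It couples $\varepsilon S_n(\varepsilon\,\cdot)$ with $X_0$ on $\mathcal H$, except with probability $C\Lambda\varepsilon$.

The number of sample hyperplanes passing within $\sqrt d\,\varepsilon^2$ of a given grid point is binomial with bounded mean. Also $\max_i|Y_i|\le\sqrt\Lambda$ w.o.p. Hence, w.o.p., rounding any $h\in B(0,\Lambda/2)$ to the grid changes $\varepsilon S_n(\varepsilon h)$ by at most $\Lambda\varepsilon$. The same holds for $G+f$ by the Gaussian modulus of continuity, since $\operatorname{Var}(G(h)-G(h'))\le C|h-h'|$.

By Lemma 4(a), all the rescaled maximizers lie in $B(0,\Lambda/2)$ w.o.p. So, on the coupling event and w.o.p.,
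$$|\hat\theta_n/\varepsilon-\hat h(X_0)|\le\rho_{\Lambda\varepsilon}(X_0)+\sqrt d\,\varepsilon^2.$$
The same bound holds for $\tau$ and $X_1$. Combining this with (14), (20) and the Lipschitz bound on $\phi$,
$$|\mathbb E\phi(H)-\mathbb E\phi(\tau)|\lesssim\varepsilon(1+Q)\quad\text{for }H=\hat\theta_n/\varepsilon\text{ or }H=\hat h(X_\lambda).\tag{21}$$

### 5.5 Conclusion

We first show that
$$\mathbb P(\tau\in\Gamma^r)\lesssim r\qquad(r\le1).\tag{22}$$
The process $G$ has stationary increments. So adding $h^\top Ve$ to the limit criterion changes the law of its maximizer to that of $\tau+e$. On $B(0,\Lambda)$ this is the shift in (CM) with $k=u^\top(\mathbb EUU^\top)^{-1}Ve$, for which $\sigma\le C\sqrt\Lambda\,|e|$.

For $|e|\le1/\Lambda$ and every Borel set $E$, it follows that
$$\mathbb P(\tau\in E)\le2\,\mathbb P(\tau+e\in E)+\text{negligible}.$$
Averaging over $e$ gives $\mathbb P(\tau\in E)\lesssim\operatorname{vol}E$. By convexity, $\operatorname{vol}(\Gamma^r\cap B(0,\Lambda))\le C\Lambda^{d-1}r$. This proves (22).

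Apply (21) to a test function equal to $1$ on $\Gamma^r$ and to $0$ outside $\Gamma^{2r}$. For $\varepsilon\le r\le1$ this gives
$$\mathbb P(\hat h(X_\lambda)\in\Gamma^r)\lesssim r+\varepsilon(1+Q).$$
Hence $Q\lesssim1+\sqrt\varepsilon\,Q$. For small $\kappa$ the last term can be absorbed, so $Q\lesssim1$.

Now sandwich $1_{\mathcal C}$ between two test functions with $r=\varepsilon$ that agree outside $\Gamma^\varepsilon$. By (21) and (22), the distance in Theorem 2 is $O(\Lambda^{k_0}\varepsilon)$. Since $\kappa$ is arbitrary, the upper bound follows.

For the lower bound, call this distance $\mathsf K_n$ and put $e=b/|b|$. By Theorem 1(b), $\mathbb E\tau=0$ and Lemma 4(a),
$$(|b|+o(1))\varepsilon\le\int\big|\mathbb P(e\cdot\hat\theta_n/\varepsilon>x)-\mathbb P(e\cdot\tau>x)\big|\,dx\le2\Lambda\mathsf K_n+\text{negligible}.$$
Thus $\mathsf K_n\ge n^{-1/3-o(1)}$. ∎

## 6. Proofs of the consequences

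**Corollary 3.** We have
$$\mathbb E|\bar\theta|^2=m^{-1}\operatorname{tr}\operatorname{Cov}(\hat\theta_n)+|\mathbb E\hat\theta_n|^2.$$
By Lemma 4, $\hat\theta_n/\varepsilon$ has uniformly bounded fourth moments, and its covariance tends to $\Sigma$. The risk statements now follow from Theorem 1. The normal limits follow from Theorem 1 and Lyapunov's theorem, since $m=o(N^{2/5})$ is equivalent to $m=o(n^{2/3})$.

The minimax lower bound is the usual two-point argument. Let $T$ be uniform on $[-1,1]$, let $U$ be an independent uniformly chosen coordinate vector, and let $\Theta=[-1,1]^d$. Let $Y=\mu(T)$ plus independent standard normal noise. Compare
$$\mu(t)=-t\quad\text{with}\quad\mu(t)=-t+h^2\psi(t/h),\qquad h=N^{-1/5},$$
where $\psi$ is smooth, compactly supported and equal to $1$ near $0$. For large $N$, both models satisfy (A1)–(A3) after recentring, with a common $c_0$. The Kullback–Leibler divergence between the two samples is $O(Nh^5)=O(1)$. Their parameters differ by $\sqrt d\,h^2$. Le Cam's lemma bounds the maximal risk below by a constant times $N^{-4/5}$. ∎

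**Formula (1).** Let $d=1$ and $U=1$, and evaluate $v,\alpha$ and their derivatives at $0$. Brownian scaling gives
$$\Sigma=(4v/V^2)^{2/3}\operatorname{Var}(\mathsf C),\qquad\mathsf M:=\mathbb E\max_h\{G(h)-Vh^2/2\}=\text{const}\cdot v^{2/3}V^{-1/3}.$$
Differentiating $\mathsf M$ in $\sqrt v$ and in $V$ gives $\mathbb EG(\tau)=\frac43\mathsf M$ and $V\Sigma/2=\frac13\mathsf M$. Hence $\mathbb EG(\tau)=2V\Sigma$, and
$$b=\Sigma\Big(\frac{\alpha''}{2V}+\frac{v'}v\Big).$$
In isotonic regression, $\alpha=f(\mu-a)$, $v=f(\sigma^2+(\mu-a)^2)$ and $V=-f\mu'$. The terms involving $f'$ cancel, which gives (1). ∎

**The tie-breaking rule matters.** Take $d=1$, $U=1$ and $\mathbb G=\mathbb Z$. Then (10) gives $\gamma=2V\Sigma/v$, so $J(0,1)=V\Sigma/v$. The two extreme maximizers therefore have bias constants $b\pm V\Sigma/v$. A rule such as the central one is needed in Theorem 1(b).
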